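\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\GP}{\mathrm{GP}}
\newcommand{\Eb}{E_{\mathrm{b}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

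\begin{document}

\title{Condensation of fermion pairs and Gross--Pitaevskii theory from the many-body Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a dilute gas of spin-$1/2$ fermions in $\R^3$ whose local pair interaction binds two particles of opposite spin and is stable against the formation of larger clusters. We start from the many-body Hamiltonian and make no quasi-free approximation. For a trapped gas in the Gross--Pitaevskii limit we prove that the pairs condense completely, and that the energy and the order parameter are given by the Gross--Pitaevskii functional. We also find the two leading terms of the energy density in the thermodynamic limit. The coupling constant is the exact scattering length of two pairs, which is strictly smaller than the value predicted by quasi-free states.
\end{abstract}

\section{Introduction, set-up and main results}

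\subsection{Introduction}

In 1957 Bardeen, Cooper and Schrieffer (BCS) explained superconductivity as a condensation of fermion pairs \cite{BCS}. Their trial states also make sense when the attraction binds two fermions into a molecule, and they then describe a Bose--Einstein condensate of molecules \cite{Leggett,NSR}. Such condensates have been produced in gases of fermionic atoms since 2003 \cite{GRJ}. In this regime the BCS ansatz is expected to be qualitatively right and quantitatively wrong. For contact interactions it predicts that the scattering length of two molecules is twice that of two atoms, while the four-body calculation of Petrov, Salomon and Shlyapnikov gives the factor $0.6$ \cite{PSS}.

Most of the mathematical theory of pairing concerns the BCS functional, see \cite{HHSS,review}. Frank, Hainzl, Seiringer and Solovej derived Ginzburg--Landau theory from it near the critical temperature \cite{FHSS}, and this has been extended to general external fields \cite{DHM} and to critical points \cite{FHO}. Deuchert \cite{Deuchert} treated an infinite sample of atoms in an external potential and bounded its BCS free energy from below by terms of Ginzburg--Landau type. For potentials with a bound state, Hainzl and Seiringer showed that the BCS functional reduces at low density to the Gross--Pitaevskii (GP) functional \cite{HS}. Later works treat direct and exchange terms \cite{BHS}, dynamics \cite{HSch}, domains \cite{FLS} and traps \cite{CC}. All these results take the restriction to quasi-free states for granted. They leave open whether fermions with a local pair potential really form a condensate of pairs, and which functional describes it.

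For the many-body problem, the BCS functional is known to be exact for the reduced BCS Hamiltonian, whose interaction is nonlocal and of mean-field type, see \cite{HP} and the references there. On the lattice at half filling, long-range order of pairs has been proved for a model with $\pi$ flux and pair hopping \cite{Koma} and, very recently, for the strongly attractive Hubbard model \cite{MS}. In the continuum, the energy of the dilute Fermi gas is understood for repulsive potentials \cite{LSS}, which have no bound pairs. For bosons with a repulsive potential, the energy at low density \cite{Dyson,LY}, the GP functional \cite{LSY} and condensation in the GP limit \cite{LS02} are classical results, and Yin \cite{Yin} allowed a small attractive part in the energy formula. The proofs of the lower bounds discard or absorb parts of the interaction. This is not possible for a gas of molecules, where the attraction is responsible for the leading term of the energy and the molecules exchange their constituents when they collide.

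In this work we derive GP theory and complete pair condensation from the many-body Hamiltonian of fermions with a fixed local interaction. To our knowledge this is the first proof of pair condensation for such a Hamiltonian in the continuum. Apart from the existence of a bound state, the essential hypothesis is a stability condition. We show that it is necessary up to a borderline case, and that it holds whenever equal spins repel each other strongly enough.

\subsection{Set-up}

\subsubsection{The Hamiltonian}

We consider $n$ particles of spin up at $x_1,\dots,x_n$ and $m$ particles of spin down at $y_1,\dots,y_m$. Opposite spins interact through a potential $V$ and equal spins through a potential $U$. The Hamiltonian on $\cH_{n,m}=\bigwedge^nL^2(\R^3)\otimes\bigwedge^mL^2(\R^3)$ is
\begin{equation}
H_{n,m}=-\sum_i\Delta_{x_i}-\sum_j\Delta_{y_j}+\sum_{i,j}V(x_i-y_j)+\sum_{i<j}U(x_i-x_j)+\sum_{i<j}U(y_i-y_j).
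\end{equation}
We will assume that $-2\Delta+V$ has a negative ground state energy $-\Eb$. Its positive normalized ground state is denoted by $\varphi$. It is convenient to subtract the binding energy and to work with
\begin{equation}
K=K_{n,m}=H_{n,m}+\tfrac12\Eb(n+m).
\end{equation}
We write $K(\Psi,\Psi')$ for the associated form and $K(\Psi)=K(\Psi,\Psi)$. As in \cite{FHSS,Deuchert,HS}, the external potential is weak and varies on a scale $h^{-1}\gg1$. The Hamiltonian of $N$ trapped pairs is
\begin{equation}
H_N^W=H_{N,N}+h^2\sum_{i=1}^N\big(W(hx_i)+W(hy_i)\big).
\end{equation}
The GP limit is the limit $N\to\infty$, $h\to0$ with $Nh\to g\in(0,\infty)$. The potentials $V$, $U$, $W$ are kept fixed.

\subsubsection{The scattering length of two pairs}

For $n=m=2$ let $X_i=(x_i+y_i)/2$, $r_i=x_i-y_i$ and $Y=X_1-X_2$. After removing the centre of mass we are left with $\xi=(Y,r_1,r_2)\in\R^9$. We use the measure $dY\,dr_1\,dr_2$ and the norm $|\xi|^2=Y^2+(r_1^2+r_2^2)/2$. Both are invariant under permutations of the particles. The operator $K_{2,2}$ becomes
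\begin{equation}
\sk=-\Delta_Y+\sum_{i=1}^2\big(-2\Delta_{r_i}+V(r_i)+\Eb\big)+\mathcal V,
\end{equation}
where $\mathcal V=V(x_1-y_2)+V(x_2-y_1)+U(x_1-x_2)+U(y_1-y_2)$. A function of $\xi$ is called antisymmetric if it is odd under $x_1\leftrightarrow x_2$ and under $y_1\leftrightarrow y_2$. Let $\tau$ be the second of these exchanges and put $\varphi_2=\varphi(r_1)\varphi(r_2)$. For an even function $f(Y)$, the function
\[
[f]=(1-\tau)(f\varphi_2)
\]
is antisymmetric. In particular $[1]$ describes two pairs at rest, and $F=\sk[1]=(1-\tau)(\mathcal V\varphi_2)$ decays exponentially in $|\xi|$. We define the scattering length $a$ of two pairs by
\begin{equation}\label{eq:a}
8\pi a=\inf_w\big\{\la[1],F\ra-2\la w,F\ra+\la w,\sk w\ra\big\},
\end{equation}
where $w$ runs through the real antisymmetric functions in $C_c^\infty(\R^9)$. Lemma~\ref{lem:scatt} shows that this is the usual notion: the equation $\sk\Theta=0$ has an antisymmetric solution which behaves like $(1-a/|Y|)\varphi_2$ when the two pairs are far apart.

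\subsubsection{The Gross--Pitaevskii functional and pair condensation}

For $a>0$ let $E^{\GP}$ be the minimum of
\begin{equation}
\mathcal E^{\GP}(\psi)=\int_{\R^3}\Big(\tfrac12|\nabla\psi|^2+2W|\psi|^2+2\pi ag|\psi|^4\Big)
\end{equation}
under the constraint $\|\psi\|_2=1$. There is a unique positive minimizer $\psi_0$, and it is continuous and vanishes at infinity \cite{LSY}. The corresponding pair wave function is
\begin{equation}
\alpha_h(x,y)=h^{3/2}\,\psi_0\Big(h\,\frac{x+y}2\Big)\,\varphi(x-y).
\end{equation}
The operator $B(\alpha):\cH_{N,N}\to\cH_{N-1,N-1}$ that annihilates a pair in the state $\alpha\in L^2(\R^6)$ is given by $B(\alpha)\Psi=N\int\overline{\alpha(x_1,y_1)}\,\Psi\,dx_1dy_1$. It obeys Yang's bound \cite{Yang}
\begin{equation}\label{eq:yang}
\|B(\alpha)\Psi\|^2\le N\|\alpha\|^2\|\Psi\|^2 .
\end{equation}
Indeed, if $\alpha=\sum_ks_kf_k\otimes f_k'$ is a singular value decomposition, then $\|B(\alpha)\Psi\|\le\sum_ks_k\|a_\uparrow(f_k)\Psi\|$, because fermionic annihilation operators have norm one. Pair condensation, or off-diagonal long-range order, means that the left side of \eqref{eq:yang} is of order $N$ for normalized $\Psi$ and some normalized $\alpha$. We call it complete if the bound is asymptotically attained.

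\subsection{Main results}

Our first assumption fixes the class of potentials.

\begin{assumption}\label{ass:1}
The potentials $V$ and $U$ are real, bounded, radial and compactly supported, and $-2\Delta+V$ has a negative eigenvalue. The potential $W\ge0$ is continuous and tends to infinity at infinity.
\end{assumption}

We choose the unit of length so that $V$ is supported in the unit ball. Let $\cP_s$ be the number of pairs of particles that have equal spin and distance at most $s$. The second assumption says that no cluster is bound more strongly, per particle, than a pair, and that this remains true under small changes of $U$.

\begin{assumption}\label{ass:2}
For every $s>0$ there is an $\varepsilon>0$ such that $K_{n,m}\ge\varepsilon\cP_s$ on $\cH_{n,m}$ for all $n,m$.
\end{assumption}

\begin{remark}
The condition $K_{n,m}\ge0$ is necessary for our results. If it fails for some $(n,m)$, then it also fails for $(m,n)$, and well separated copies of the two clusters have an energy below $-N(\Eb+c)$ with $c>0$. Assumption~\ref{ass:2} therefore excludes, apart from unstable systems, only those on the border of instability.
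\end{remark}

The assumption can be satisfied for every $V$.

\begin{proposition}\label{prop:stable}
For every $V$ as in Assumption~\ref{ass:1} there are $C_*,R_*>0$ such that Assumption~\ref{ass:2} holds whenever $U(x)\ge C_*\one(|x|\le R_*)$.
\end{proposition}

Our main result is the following.

\begin{theorem}\label{thm:GP}
Let Assumptions~\ref{ass:1} and~\ref{ass:2} hold. Then $0<a<\infty$, and in the GP limit
\begin{equation}\label{eq:energy}
\inf\operatorname{spec}H_N^W=-N\Eb+Nh^2\big(E^{\GP}+o(1)\big).
\end{equation}
Moreover, there is a constant $c_0>0$ such that, as operators on $\cH_{N,N}$,
\begin{equation}\label{eq:lower}
H_N^W\ge-N\Eb+Nh^2\big(E^{\GP}-o(1)\big)+c_0h^2\big(N-B(\alpha_h)^*B(\alpha_h)\big).
\end{equation}
In particular, normalized states $\Psi_N$ whose energy is within $o(Nh^2)$ of the ground state energy show complete pair condensation:
\begin{equation}\label{eq:BEC}
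\lim_{N\to\infty}N^{-1}\|B(\alpha_h)\Psi_N\|^2=1 .
\end{equation}
\end{theorem}

The second result is the analogue for fermion pairs of the formula of Dyson, Lieb and Yngvason. Let $E(N,L)$ be the ground state energy of $H_{N,N}$ in a cube of side $L$ with Dirichlet boundary conditions. Let $e_+(\rho)$ and $e_-(\rho)$ be the upper and lower limits of $E(N,L)/L^3$ as $L\to\infty$ and $N/L^3\to\rho$.

\begin{theorem}\label{thm:TL}
Let Assumptions~\ref{ass:1} and~\ref{ass:2} hold. Then, as $\rho\to0$,
\begin{equation}
e_\pm(\rho)=-\Eb\rho+2\pi a\rho^2\big(1+o(1)\big).
\end{equation}
\end{theorem}

\begin{remark}
Let $\hat\varphi(p)=\int e^{-ipx}\varphi(x)\,dx$. Choosing $w=0$ in \eqref{eq:a} and using $V\varphi=(2\Delta-\Eb)\varphi$, we find
\begin{equation}\label{eq:born}
2\pi a<\int(2p^2+\Eb)|\hat\varphi(p)|^4\frac{dp}{(2\pi)^3}+\int(V+U)-\int U\,|\varphi*\varphi|^2 .
\end{equation}
The inequality is strict, since $w=0$ can only be optimal if $F=0$, which would give $a=0$. Up to normalization, the first term on the right is the coupling constant derived from the BCS functional in \cite{HS}. The other two are direct and exchange terms of the kind found in \cite{BHS}. Thus quasi-free states give the correct form of the macroscopic functional, but only the first Born approximation of its coupling constant.
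\end{remark}

\begin{remark}
We prove condensation in the GP limit only. As for bosons in \cite{LY,LS02}, our statement in the thermodynamic limit concerns the energy. We do not treat potentials without a bound state, and we do not verify Assumption~\ref{ass:2} in the zero-range limit considered in \cite{PSS}.
\end{remark}

\section{Proof of Theorem~\ref{thm:GP}}

The proof has three steps. It rests on the observation that in the GP limit the total energy above $-N\Eb$ is of order $Nh^2\sim h$, which is much smaller than the binding energy of a single pair. In Step~1 we show that a state with such an energy consists, with high probability, of $N$ well separated pairs, and we associate a bosonic wave function to it. The interaction energy comes from the remaining rare configurations, and we do not analyse the given state there. Instead, in Step~2 we dress a regular bosonic function $\Phi$ with the four-body scattering solution and compute the action of $K$ on the resulting fermionic state $D\Phi$. In Step~3 we use $D\Phi$ as a trial state for the upper bound, and as a test function in the inequality $K(\Psi-D\Phi)\ge0$ for the lower bound.

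This use of test functions is modelled on homogenization theory \cite{CM}. It is also related to the Schur complement approach to the Bose gas in \cite{BBCO}. A separation of high and low momenta for the purpose of a lower bound appears in \cite{LSS,LS06}.

We write $A\lesssim B$ if $A\le CB$ with a constant independent of the particle numbers and of $h$, and $\la\cdot\ra=\la\Psi,\cdot\,\Psi\ra$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. We will often use that $\varphi\in C^1\cap H^2$ is a multiple of $e^{-\sqrt{\Eb/2}\,|r|}/|r|$ outside the unit ball.

\subsection{Step 1: A-priori bounds and the bosonic wave function}

Let $R\ge8$ be a constant, to be chosen in Lemma~\ref{lem:apriori}. For a pair $p=(i,j)$ of particles of opposite spin, let $X_p=(x_i+y_j)/2$ and $r_p=x_i-y_j$. Let $d_p$ be the distance from $X_p$ to the nearest of the other particles. We call $p$ \emph{isolated} if
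\begin{equation}
d_p>R\quad\text{and}\quad|r_p|<d_p/4 .
\end{equation}
In this case all other particles are farther than $7d_p/8$ from $x_i$ and from $y_j$. Hence $x_i$ and $y_j$ are each other's nearest neighbours, and each particle belongs to at most one isolated pair. For $s\ge R$ let $\cN_s$ be the number of particles that do not belong to an isolated pair with $d_p>s$. Let $\cS$ be the number of isolated pairs with $|r_p|\ge d_p/8$.

Since $d_p$ does not depend on $r_p$, the set on which $p$ is isolated is a ball in the variable $r_p$ (or empty) once $X_p$ and the other particles are fixed. Let $Q_p$ be the projection onto the orthogonal complement of $\varphi$ in $L^2$ of this ball. We define
\begin{equation}
\cT(\Psi)=\sum_p\int_{p\text{ isolated}}|\nabla_{X_p}\Psi|^2,\qquad\cQ(\Psi)=\sum_p\int_{p\text{ isolated}}|Q_p\Psi|^2 .
\end{equation}
A function $f=z\varphi+Q_pf$ on the ball satisfies, uniformly in the radius,
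\begin{equation}\label{eq:fibre}
\|f\|^2\lesssim\|f\|^2_{L^2(|r|<1)}+\|Q_pf\|^2,\qquad\|f\|^2_{L^2(|r|\ge s)}\le2\|Q_pf\|^2+Ce^{-cs}\|f\|^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:tail}
\big\la\#\{p\text{ isolated}:|r_p|\ge s\}\big\ra\le2\cQ(\Psi)+Ce^{-cs}(n+m)\|\Psi\|^2 .
\end{equation}

We also need two counting estimates. First, dividing space into cubes of diameter one shows that a set $A$ of particles contains at most $C_s(\cP_1+|A|)$ pairs at distance at most $s$. Second, at most $29\cP_{2s}$ particles have two others within distance $s$. Indeed, at most $2\cP_s$ of them have a particle of equal spin within distance $s$. Each of the rest is within distance $s$ of both members of a pair counted by $\cP_{2s}$. Those belonging to a given pair have equal spin, hence are $s$-separated, and so number at most $27$. The two estimates imply, with a universal constant,
\begin{equation}\label{eq:count}
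\#\{p:|r_p|\le1,\ d_p\le2R\}\le C\cP_{5R}.
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $K^0$ be the form $K$ with $U=0$. There are constants $R$, $C$, $C_*$, depending only on $V$, such that for all $n,m$, all $\Psi\in H^1$ and all $s\ge R$,
\begin{equation}\label{eq:apriori}
\cT(\Psi)+\cQ(\Psi)+\la\cS+\cP_{5R}+s^{-3}\cN_s\ra\le C\big(K^0(\Psi)+C_*\la\cP_{5R}\ra\big).
\end{equation}
Under Assumption~\ref{ass:2} the right side is $\lesssim K(\Psi)$ for $\Psi\in\cH_{n,m}$.
\end{lemma}

\begin{proof}
For a bounded function $\omega\ge0$ on $(R,\infty)$, extended by $\omega(\infty)=0$, let $\cM[\omega]=\sum_p\int_{p\text{ isolated}}\omega(d_p)|\Psi|^2$. We claim that
\begin{equation}\label{eq:dyson}
\cM[\omega]\le C\Big(\|\omega\|_\infty+\int_R^\infty\omega(t)t^2dt\Big)\big(\cT(\Psi)+\cQ(\Psi)+\la\cP_{5R}\ra\big)
\end{equation}
with $C$ independent of $R$. By \eqref{eq:fibre} it suffices to bound the contribution of $|r_p|<1$. There, $p$ is isolated if and only if $d_p>R$. The part with $d_p\le2R$ is covered by \eqref{eq:count}. For the rest we argue as in Dyson's lemma \cite{Dyson,LY}. Fix $r_p$ and the other particles, and let $X_p$ move along a ray that starts at one of them and leaves its Voronoi cell at distance $t_0$. On this segment $d_p$ is the distance $t$ from the starting point. For $2R<t<t_0$ the Schwarz inequality gives
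\[
|\Psi(t)|^2\le2\int_R^{2R}|\Psi(s)|^2s^2ds+2\int_R^{t_0}|\partial_s\Psi(s)|^2s^2ds .
\]
We multiply by $\omega(t)t^2$, integrate over all variables, sum over $p$ and use \eqref{eq:count} again. This proves \eqref{eq:dyson}.

We now assign to each isolated pair its potential $V(r_p)$, the constant $\Eb$, and its kinetic energy $\frac12|\nabla_{X_p}\Psi|^2+2|\nabla_{r_p}\Psi|^2$. A pair that is not isolated contributes to the potential only if $|r_p|\le1$ and $d_p\le R$. Lemma~\ref{lem:neumann}, applied in each variable $r_p$, and \eqref{eq:count} therefore give
\[
K^0(\Psi)\ge\tfrac12\cT(\Psi)+c\cQ(\Psi)-C\cM[e^{-ct}]+\tfrac12\Eb\la\cN_R\ra-C\la\cP_{5R}\ra .
\]
For large $R$, the third term is absorbed by means of \eqref{eq:dyson}. This bounds $\cT$, $\cQ$ and $\la\cN_R\ra$. The remaining bounds follow from \eqref{eq:dyson}, because $\la\cN_s\ra=\la\cN_R\ra+2\cM[\one_{(R,s]}]$ and, by \eqref{eq:fibre}, $\la\cS\ra\le2\cQ(\Psi)+C\cM[e^{-ct}]$. The last statement holds since $|K-K^0|\le C\cP_s$ for some $s$.
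\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Take $R_*=5R$. Then $K\ge K^0+C_*\cP_{5R}$. For $s\ge R$, every particle with a neighbour of equal spin within distance $s$ is counted by $\cN_{2s}$. The first counting estimate gives $\cP_s\le C_s(\cP_1+\cN_{2s})$, and \eqref{eq:apriori} completes the proof.
\end{proof}

From now on Assumptions~\ref{ass:1} and~\ref{ass:2} are in force. Suppose that all particles lie in a cube of side $L$. The centres of the isolated pairs with $d_p>s$ are $7s/8$-separated, so there are at most $C(1+L/s)^3$ of them. If $n+m$ exceeds a suitable constant and $s=\max\{R,C'L(n+m)^{-1/3}\}$ with $C'$ large, then $\cN_s\ge(n+m)/2$. For such $n+m$ and normalized $\Psi$ supported in the cube, Lemma~\ref{lem:apriori} yields
\begin{equation}\label{eq:box}
K(\Psi)\ge c(n+m)\min\{1,(n+m)L^{-3}\}.
\end{equation}

For the rest of this section we work in the GP limit with $n=m=N$, and we set
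\begin{equation}
\lambda=(\ln N)^2,\qquad\ell=N^{1/20}.
\end{equation}
We write $A\lessapprox B$ if $A\le C(\ln N)^CB$. Let $u$ be the normalized multiple of $\chi(2|r|/\lambda)\varphi(r)$. It is supported in $|r|\le\lambda$, and $\|u-\varphi\|_{H^2}=O(N^{-\infty})$.

We use the coordinates $X_i=(x_i+y_i)/2$, $r_i=x_i-y_i$ and $X=(X_1,\dots,X_N)$. If $\Xi$ is symmetric under permutations of the $N$ pairs $(x_i,y_i)$, then
\[
\cA\,\Xi=(N!)^{-1/2}\sum_{\pi\in S_N}\operatorname{sgn}(\pi)\,\Xi(x_1,y_{\pi(1)};\dots;x_N,y_{\pi(N)})
\]
lies in $\cH_{N,N}$, and $\la\cA\,\Xi,\Psi\ra=\sqrt{N!}\,\la\Xi,\Psi\ra$ for $\Psi\in\cH_{N,N}$. For $k=0,1$ let $\Sigma_k$ be the set where all $|r_i|\le2\lambda$ and at most $k$ of the distances $|X_i-X_j|$, $i<j$, are smaller than $10\lambda$. The images of $\Sigma_0$ under the permutations of the $y_j$ are disjoint, and those of $\Sigma_1$ cover each point at most twice. Hence
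\begin{equation}\label{eq:Abound}
\|\cA\,\Xi\|=\|\Xi\|\ \text{ if }\ \Xi=0\text{ off }\Sigma_0,\qquad\|\cA\,\Xi\|\le\sqrt2\,\|\Xi\|\ \text{ if }\ \Xi=0\text{ off }\Sigma_1 .
\end{equation}
Let $t(X)=\min_{i<j}|X_i-X_j|$ and $G=1-\chi(t/10\lambda)$. We define $I:L^2_{\rm sym}(\R^{3N})\to\cH_{N,N}$ and its adjoint $J$ by
\begin{equation}
I\Phi=\cA\big(G\Phi\,u^{\otimes N}\big),\qquad J\Psi=\sqrt{N!}\;G\int u^{\otimes N}\,\Psi\,dr_1\cdots dr_N .
\end{equation}
Then $JI=G^2$ and $\|I\|\le1$. The function $J\Psi$ is the bosonic wave function of $\Psi$.

\begin{lemma}\label{lem:J}
For normalized $\Psi\in\cH_{N,N}$,
\[
\|\Psi-IJ\Psi\|^2\le1-\|J\Psi\|^2\lesssim\lambda^3K(\Psi)+O(N^{-\infty}),\qquad\|\nabla J\Psi\|^2\lesssim\lambda K(\Psi).
\]
\end{lemma}

\begin{proof}
The first inequality follows from $\|I\|\le1$. Let $\Omega$ be the set where $t\ge20\lambda$ and all $|r_i|\le\lambda$. If $\cN_{21\lambda}=0$ and all isolated pairs have $|r_p|\le\lambda$, then the configuration lies in one of the $N!$ images of $\Omega$. By \eqref{eq:tail} and Lemma~\ref{lem:apriori},
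\[
1-N!\int_\Omega|\Psi|^2\lesssim\lambda^3K(\Psi)+O(N^{-\infty}).
\]
On $\Omega$ we have $G=1$, and all pairs $(i,i)$ are isolated. Let $P_i$ project onto $\varphi$ in $L^2(|r_i|\le\lambda)$. Since $1-\prod_iP_i\le\sum_i(1-P_i)$, applying $\prod_iP_i$ lowers $N!\int_\Omega|\Psi|^2$ by at most $\cQ(\Psi)$. Replacing $\varphi$ by $u$ costs $O(N^{-\infty})$. This proves the second inequality.

All pairs $(i,i)$ are also isolated on the support of $Gu^{\otimes N}$. The part of $\|\nabla J\Psi\|^2$ in which the derivative falls on $\Psi$ is thus $\lesssim\cT(\Psi)$. Since $|\nabla G|\lesssim\lambda^{-1}\one(t\le20\lambda)$, the other part is $\lesssim\lambda^{-2}\la\cN_{21\lambda}\ra\lesssim\lambda K(\Psi)$.
\end{proof}

\subsection{Step 2: The action of the Hamiltonian on dressed states}

Let $\cL=1-h^{-1}\Delta$, where $\Delta$ is the Laplacian on $\R^{3N}$. We call a sequence of functions $\Phi\in L^2_{\rm sym}(\R^{3N})$ \emph{regular} if $\|\cL^3\Phi\|\lessapprox1$. The following lemma shows that collisions are rare in regular states, and that double collisions are much rarer. We write $f_{ij}=f(X_i-X_j)$. Let $\fn$ be the number of pairs $i<j$ with $|X_i-X_j|\le20\ell$, and let $\fn_{ij}$ be the number of such pairs other than $(i,j)$.

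\begin{lemma}\label{lem:coll}
For $0\le f\in L^1(\R^3)$ we have, as quadratic forms on $L^2(\R^{3N})$,
\begin{align}
\sum_{i<j}f_{ij}&\lesssim h\|f\|_1\cL^2,\label{eq:c1}\\
\sum_{i,j,k\ \mathrm{distinct}}f_{ij}|X_i-X_k|^{-2}&\lesssim h^2\|f\|_1\cL^3,\label{eq:c2}\\
\sum_{i<j}f_{ij}\,\fn_{ij}&\lesssim h^2\ell^3\|f\|_1\cL^4 .\label{eq:c3}
\end{align}
\end{lemma}

\begin{proof}
Let $S_i=1-h^{-2}\Delta_i$. These operators commute, and $\sum_iS_i\lesssim h^{-1}\cL$. We have $f_{12}\lesssim h^3\|f\|_1S_1S_2$. For $h=1$ this well-known bound follows from the Schwarz inequality in Fourier space and $\sup_q\int(1+p^2)^{-1}(1+(q-p)^2)^{-1}dp<\infty$, and the general case follows by scaling. Using Hardy's inequality in $X_3$ first, we obtain $f_{12}|X_1-X_3|^{-2}\lesssim h^5\|f\|_1S_1S_2S_3$. Using the two-body bound twice, we obtain $f_{12}f'_{34}\lesssim h^6\|f\|_1\|f'\|_1S_1S_2S_3S_4$. Summation gives \eqref{eq:c1} and \eqref{eq:c2}. In \eqref{eq:c3}, two pairs with a common index are estimated by $\one(|Y|\le20\ell)\lesssim\ell^2|Y|^{-2}$ and \eqref{eq:c2}, and two disjoint pairs by the last bound.
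\end{proof}

Next we truncate the scattering solution. Put $\omega_0(Y)=a(1-\chi(|Y|))/|Y|$. By Lemma~\ref{lem:scatt} there is an antisymmetric $w_0$, exponentially decaying in $H^2(\R^9)$, with $\sk([1-\omega_0]-w_0)=0$. Since $(1-\tau)w_0=2w_0$, the function
\[
q_0=\sk\big((1-\omega_0)\varphi_2-\tfrac12w_0\big)=(\Delta\omega_0)\varphi_2+\mathcal V(1-\omega_0)\varphi_2-\tfrac12\sk w_0
\]
satisfies $\tau q_0=q_0$. It decays exponentially in $L^2$, because $\Delta\omega_0$ has compact support. With $u_2=u(r_1)u(r_2)$ we define
\begin{gather*}
\eta=\chi(|Y|/\ell)\,\omega_0\,u_2+\tfrac12\chi(2|\xi|/\lambda)\,w_0,\qquad q=\chi(2|\xi|/\lambda)\,q_0,\\
v(Y)=\frac{a\,\chi''(|Y|/\ell)}{\ell^2|Y|}.
\end{gather*}
The potential $v$ is supported in $\ell\le|Y|\le2\ell$, and $|v|\lesssim\ell^{-3}$ and $\int v=4\pi a$. From $\Delta(\chi(|Y|/\ell)\omega_0)=\Delta\omega_0+v$ we get
\begin{equation}\label{eq:four}
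\mathcal Vu_2-\sk\eta=v\,u_2+q+O(N^{-\infty})\quad\text{in }L^2(\R^9),\qquad\tau q=q .
\end{equation}
All terms are supported in $\{|Y|\le2\ell,\ |r_1|,|r_2|\le2\lambda\}$ and are symmetric under the exchange of the two pairs. Moreover,
\begin{equation}\label{eq:eta}
\|\eta\|^2\lesssim\ell,\qquad\|\nabla_Y\eta\|+\sup_Y\|\eta(Y,\cdot)\|+\big\||Y|q\big\|\lesssim1,
\end{equation}
where the bound on the supremum uses $H^2(\R^3)\subset L^\infty(\R^3)$.

We remove double collisions with the cut-off
\[
G_2=\chi(\sigma),\qquad\sigma=\sum_{i<j}\chi\big(|X_i-X_j|/10\ell\big)^2 .
\]
It equals one if $\fn\le1$, and it vanishes if two of the distances are at most $10\ell$. By the Schwarz inequality $|\nabla\sigma|^2\lesssim\sigma\fn$, and clearly $|\Delta\sigma|\lesssim\fn$. With $\fm=(\fn-1)_+$ we therefore have
\begin{equation}\label{eq:G2}
(1-G_2)+|\nabla G_2|^2+|\Delta G_2|\lesssim\fm,\qquad\fm\le\fm^2\le\fn(\fn-1)\lesssim h^2\ell^6\cL^4,
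\end{equation}
where the last step is \eqref{eq:c3}.

For a function $f$ of $\xi$, let $f^{(ij)}=f(X_i-X_j,r_i,r_j)\prod_{k\ne i,j}u(r_k)$. The dressed state and the effective bosonic Hamiltonian are
\begin{equation}
D\Phi=\cA\,\Xi,\quad\Xi=G_2\Phi\,\Big(u^{\otimes N}-\sum_{i<j}\eta^{(ij)}\Big),\qquad H_v=-\tfrac12\Delta+\sum_{i<j}v_{ij}.
\end{equation}
The next lemma is the central estimate. Note that no regularity beyond finite energy is required of $\Psi$.

\begin{lemma}\label{lem:main}
Let $\Phi$ be regular. Then $\|(1-G)\Phi\|\lessapprox h^{1/2}$ and $\|D\Phi-I\Phi\|\lessapprox(h\ell)^{1/2}$. For all $\Psi\in\cH_{N,N}\cap H^1$,
\begin{equation}\label{eq:inter}
\big|K(D\Phi,\Psi)-\la H_v\Phi,J\Psi\ra\big|\lessapprox h\ell^{9/2}K(\Psi)^{1/2}+h^2\|\Psi\| .
\end{equation}
Moreover,
\begin{equation}\label{eq:KD}
K(D\Phi)=\la\Phi,H_v\Phi\ra+o(h).
\end{equation}
\end{lemma}

\begin{proof}
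Let $\Phi'=G_2\Phi$. By \eqref{eq:c1} and \eqref{eq:G2} we have $\|(1-G)\Phi\|\lessapprox h^{1/2}$ and $\|\Phi-\Phi'\|\lessapprox h\ell^3$. On the support of $\Phi'$ at most one $\eta^{(ij)}$ is nonzero, so \eqref{eq:c1} and \eqref{eq:eta} give $\|\Phi'\sum\eta^{(ij)}\|^2\lessapprox h\ell$. With \eqref{eq:Abound} this proves the bound on $D\Phi-I\Phi$.

Lemma~\ref{lem:coll} and \eqref{eq:G2}, applied to $\Phi$ and $\nabla\Phi$, also give
\begin{equation}\label{eq:Phiprime}
\|\Delta\Phi'\|\lessapprox h\ell^3,\qquad\sum_{i<j}\int f_{ij}|\nabla\Phi'|^2\lessapprox h^2\ell^3\|f\|_1
\end{equation}
for every $f\ge0$ supported in $|Y|\le20\ell$. Here we used that $\fm=\fn_{ij}$ on the support of $f_{ij}$.

We now compute $K\Xi$. Where $\Phi'\eta^{(ij)}\ne0$, all distances other than $|X_i-X_j|$ exceed $10\ell$, so the only interaction between different pairs is the one between $i$ and $j$. Using $(-2\Delta+V+\Eb)u=O(N^{-\infty})$ and \eqref{eq:four}, we obtain
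\begin{equation}
K\Xi=G\,(H_v\Phi)\,u^{\otimes N}+\mathcal R_1+\mathcal R_2+\mathcal R_3+\mathcal R_4+O(N^{-\infty}),
\end{equation}
where
\begin{align*}
\mathcal R_1&=\Big(\tfrac12G\Delta\Phi-\tfrac12\Delta\Phi'+(G_2-G)\sum_{i<j}v_{ij}\Phi\Big)u^{\otimes N},&
\mathcal R_2&=\tfrac12(\Delta\Phi')\sum_{i<j}\eta^{(ij)},\\
\mathcal R_3&=\sum_{i<j}(\nabla_i-\nabla_j)\Phi'\cdot(\nabla_Y\eta)^{(ij)},&
\mathcal R_4&=\Phi'\sum_{i<j}q^{(ij)} .
\end{align*}
All terms vanish off $\Sigma_1$, and each $\mathcal R_k$ vanishes where $\fn=0$. The last term in $\mathcal R_1$ is nonzero only if $\fn\ge2$, and is then $\lesssim\fm|\Phi|u^{\otimes N}$. In $\mathcal R_2$ and $\mathcal R_3$ the summands have disjoint supports. Hence \eqref{eq:eta}, \eqref{eq:G2} and \eqref{eq:Phiprime} give $\|\mathcal R_k\|\lessapprox h\ell^3$ for $k=1,2,3$.

The term $\mathcal R_4$ becomes small only after antisymmetrization. Write $X_i=Z+Y/2$ and $X_j=Z-Y/2$, and regard $\Phi'$ as a function of $Y$ with values in $L^2$ of the other variables. All summands in \eqref{eq:Phiprime} are equal and $f$ is arbitrary, so this function is Lipschitz on $|Y|<20\ell$ with a constant $\lessapprox h^2\ell^{3/2}$. Let $\Phi'_{ij}$ be its value at $Y=0$. The exchange $y_i\leftrightarrow y_j$ leaves $Z$ and $q$ invariant, so $\Phi'_{ij}q^{(ij)}$ is even under it and drops out of $\cA$. We may therefore replace $\mathcal R_4$ by
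\[
\mathcal R_4'=\sum_{i<j}(\Phi'-\Phi'_{ij})\,q^{(ij)} .
\]
Where the summand $(i,j)$ is nonzero, $|X_i-X_j|\le\lambda$ and all other distances exceed $9\ell$. Thus $\mathcal R_4'$ vanishes off $\Sigma_1\cap\{\fn\ge1\}$, its summands have disjoint supports, and $\|\mathcal R_4'\|^2\lessapprox N^2h^4\ell^3\||Y|q\|^2\lesssim h^2\ell^3$.

On $\Sigma_1\cap\{\fn\ge1\}$, two particles of equal spin are within distance $21\ell$, so $\cN_{30\ell}\ge1$. This property is invariant under permutations. Since $K$ commutes with $\cA$, \eqref{eq:Abound} shows that
\[
KD\Phi=IH_v\Phi+\mathcal R+O(N^{-\infty}),\qquad\|\mathcal R\|\lessapprox h\ell^3,\qquad\mathcal R=0\text{ where }\cN_{30\ell}=0 .
\]
By Lemma~\ref{lem:apriori}, $|\la\mathcal R,\Psi\ra|\le\|\mathcal R\|\la\cN_{30\ell}\ra^{1/2}\lessapprox h\ell^{9/2}K(\Psi)^{1/2}$. This proves \eqref{eq:inter}.

Finally, \eqref{eq:c1} and \eqref{eq:G2} give $\|H_v\Phi\|\lessapprox h+\ell^{-3}\|\fn\Phi\|\lessapprox h^{1/2}\ell^{-3/2}$ and $|\la\Phi,H_v\Phi\ra|\lessapprox h$. Since $JI=G^2$, the first part of the lemma gives $\|JD\Phi-\Phi\|\lessapprox(h\ell)^{1/2}$. Hence $|\la H_v\Phi,JD\Phi-\Phi\ra|\lessapprox h/\ell$. Taking $\Psi=D\Phi$ in \eqref{eq:inter}, we find first $K(D\Phi)\lessapprox h$ and then \eqref{eq:KD}.
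\end{proof}

\subsection{Step 3: Energy bounds and condensation}

We begin with the upper bound. Let $\psi\in C_c^\infty(\R^3)$ be normalized and $\Phi=\prod_ih^{3/2}\psi(hX_i)$. This sequence is regular, so $\|D\Phi\|\to1$ by Lemma~\ref{lem:main}. Since $v$ has integral $4\pi a$, bounded $L^1$ norm and range $2\ell\ll h^{-1}$, \eqref{eq:KD} gives
\begin{equation}\label{eq:upper}
K(D\Phi)=Nh^2\Big(\int\tfrac12|\nabla\psi|^2+2\pi ag|\psi|^4+o(1)\Big).
\end{equation}
In the states $D\Phi$ and $I\Phi$ all particles are within distance $\lambda$ of $h^{-1}\operatorname{supp}\psi$. If $\psi$ is supported in the open unit cube, \eqref{eq:box} shows that the integral in \eqref{eq:upper} is at least $cg$. As $g$ can be arbitrarily large, we conclude that $a>0$. For general $\psi$, the bounds $\|D\Phi-I\Phi\|+\|(1-G)\Phi\|\to0$ and the continuity of $W$ show that the external potential contributes $Nh^2(\int2W|\psi|^2+o(1))$. Minimizing over $\psi$ gives the upper bound in \eqref{eq:energy}.

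For the lower bound we replace $v$ by a potential of much longer range. Let $\zeta$ be a real radial Schwartz function with $\int\zeta=1$, whose Fourier transform is nonnegative and supported in the unit ball. Put
\[
\tilde v(Y)=4\pi a(\ell h)^3\zeta(\ell hY).
\]

\begin{lemma}\label{lem:soft}
If $\Phi$ is regular and $\tilde\Phi\in H^1(\R^{3N})$, then
\[
\Big|\Big\la\sum_{i<j}(v-\tilde v)_{ij}\Phi,\tilde\Phi\Big\ra\Big|\lessapprox(h/\ell)^{1/2}\big(\|\nabla\tilde\Phi\|+h^{1/2}\|\tilde\Phi\|\big).
\]
\end{lemma}

\begin{proof}
The function $v-\tilde v$ is radial and has integral zero. It is the divergence of
\[
M(Y)=\frac Y{4\pi|Y|^3}\int_{|y|<|Y|}(v-\tilde v)\,dy,\qquad|M(Y)|\lesssim(\ell+|Y|)^{-2}(1+\ell h|Y|)^{-2}.
\]
In particular $\|M\|_2^2\lesssim\ell^{-1}$, $\|M\|_1\lesssim(\ell h)^{-1}$ and $|M|\lesssim|Y|^{-2}$. The vector field $\mathbf M$ on $\R^{3N}$ with components $\mathbf M_i=\sum_{j\ne i}M_{ij}$ has divergence $2\sum_{i<j}(v-\tilde v)_{ij}$. By \eqref{eq:c1} and \eqref{eq:c2}, $|\mathbf M|^2\lesssim(h/\ell)\cL^3$. The claim follows from $\la(\operatorname{div}\mathbf M)\Phi,\tilde\Phi\ra=-\la\mathbf M\cdot\nabla\Phi,\tilde\Phi\ra-\la\mathbf M\Phi,\nabla\tilde\Phi\ra$.
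\end{proof}

Since $W\ge0$, it suffices to prove \eqref{eq:lower} along sequences of normalized states $\Psi$ with $K(\Psi)\lesssim h$. Let $\tilde\Phi=J\Psi$. By Lemma~\ref{lem:J}, $\|\nabla\tilde\Phi\|^2\lesssim\lambda h$. Let $\Phi$ be obtained from $\tilde\Phi$ by restricting its Fourier transform to the ball $|p|\le\kappa$ in $\R^{3N}$, where $\lambda h^{1/2}\le\kappa\le2\lambda h^{1/2}$. Then $\Phi$ is regular, and $\|\tilde\Phi-\Phi\|^2\lesssim\lambda^{-1}$. By Lemmas~\ref{lem:J} and~\ref{lem:main},
\begin{equation}\label{eq:close}
\|\Psi-I\Phi\|\to0,\qquad\|\Phi\|\to1,\qquad\|(1-G)\Phi\|\to0 .
\end{equation}
By the pigeonhole principle we can choose $\kappa$ such that the part of $\tilde\Phi$ with $\kappa<|p|\le\kappa+2\ell h$ has squared norm $\lesssim\ell h^{1/2}$. Multiplication by $\sum\tilde v_{ij}$ enlarges the Fourier support by less than $2\ell h$, and $\|\sum\tilde v_{ij}\|_\infty\lesssim h\ell^3$. Hence
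\begin{equation}\label{eq:cross}
\Big|\Big\la\sum_{i<j}\tilde v_{ij}\Phi,\tilde\Phi-\Phi\Big\ra\Big|\lesssim h\,\ell^{7/2}h^{1/4}=o(h).
\end{equation}
We now use $K(\Psi-D\Phi)\ge0$ and Lemma~\ref{lem:main}, and then Lemma~\ref{lem:soft}, \eqref{eq:cross} and $\la\Delta\Phi,\tilde\Phi-\Phi\ra=0$. This gives
\begin{align}
K(\Psi)&\ge2\operatorname{Re}K(D\Phi,\Psi)-K(D\Phi)=2\operatorname{Re}\la H_v\Phi,\tilde\Phi\ra-\la\Phi,H_v\Phi\ra+o(h)\nonumber\\
&=\Big\la\Phi,\Big(-\tfrac12\Delta+\sum_{i<j}\tilde v_{ij}\Big)\Phi\Big\ra+o(h).\label{eq:reduced}
\end{align}

What remains is a mean-field problem for bosons. Let $\varrho(X)=Nh^3\psi_0(hX)^2$. Since $a>0$, the potential $\tilde v$ is of positive type, and Onsager's inequality \cite{Onsager} gives
\begin{align*}
\sum_{i<j}\tilde v_{ij}&\ge\sum_i(\tilde v*\varrho)(X_i)-\tfrac12\int\varrho\,(\tilde v*\varrho)-\tfrac12N\tilde v(0)\\
&=h^2\sum_i\Big(4\pi ag\,\psi_0(hX_i)^2-2\pi ag\int\psi_0^4\Big)+o(h),
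\end{align*}
uniformly in $X$. For $\Lambda>0$, the function $W_\Lambda=\min\{W,\Lambda\}$ is bounded and uniformly continuous. By \eqref{eq:close}, the external potential contributes at least $h^2\la\Phi,\sum_i2W_\Lambda(hX_i)\Phi\ra-o(h)$. Let $\gamma$ be the one-particle density matrix of $\Phi$ in the variable $hX_1$, with trace $\|\Phi\|^2$. We have shown that
\begin{equation}\label{eq:onebody}
\frac{\la H_N^W\ra+N\Eb}{Nh^2}\ge\operatorname{Tr}(\fh_\Lambda\gamma)-2\pi ag\int\psi_0^4-o(1),\qquad\fh_\Lambda=-\tfrac12\Delta+2W_\Lambda+4\pi ag\psi_0^2 .
\end{equation}
By the GP equation, the positive function $\psi_0$ is the ground state of $\fh_\infty$, with eigenvalue $\mu_0=E^{\GP}+2\pi ag\int\psi_0^4$. Let $c_0>0$ be the spectral gap of $\fh_\infty$. For every $\delta>0$ and all large $\Lambda$,
\[
\fh_\Lambda\ge\mu_0-\delta+c_0\big(1-|\psi_0\ra\la\psi_0|\big).
\]
Indeed, normalized functions violating this bound for $\Lambda\to\infty$ would be bounded in $H^1$ and tight, and a limit point would violate the bound for $\fh_\infty$, which holds with $\delta=0$. So the right side of \eqref{eq:onebody} is at least $E^{\GP}+c_0(1-\la\psi_0,\gamma\psi_0\ra)-\delta-o(1)$.

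It remains to identify $\la\psi_0,\gamma\psi_0\ra$. Let $f(X)=h^{3/2}\psi_0(hX)$ and $\alpha=f(X)u(r)$, so that $\|\alpha-\alpha_h\|\to0$. In $B(\alpha)I\Phi$, the permutations with $\pi(1)\ne1$ do not contribute, because for them $|x_1-y_1|>\lambda$. The others give
\[
B(\alpha)I\Phi=\sqrt N\,\cA\Big(u^{\otimes(N-1)}\int f(X_1)\,G\Phi\,dX_1\Big),
\]
where $\cA$ now refers to $N-1$ pairs. By \eqref{eq:Abound}, \eqref{eq:yang} and \eqref{eq:close},
\[
N^{-1}\|B(\alpha_h)\Psi\|^2=\Big\|\int f(X_1)\,G\Phi\,dX_1\Big\|^2+o(1)=\la\psi_0,\gamma\psi_0\ra+o(1).
\]
Since $\delta$ is arbitrary, this proves \eqref{eq:lower}. Together with \eqref{eq:yang} and the upper bound, it implies \eqref{eq:energy} and \eqref{eq:BEC}. The proof of Theorem~\ref{thm:GP} is complete.

\section{Proof of Theorem~\ref{thm:TL}}

We fix a large number $g$ and define $h$ by $h^2=\rho/g$. A cube of side $h^{-1}$ then contains about $g/h$ pairs, so that $\rho\to0$ is a GP limit for this cube. In this section $o(1)$ refers to $\rho\to0$ at fixed $g$.

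\subsection{Upper bound}

Let $\psi$ be smooth, normalized and supported in the open unit cube. We fill the large box with cubes of side $h^{-1}$ and use in each of them the normalized trial state from \eqref{eq:upper} with $\lceil g/h\rceil+1$ pairs. For small $\rho$, different cubes do not interact. For large $L$ there are more cubes than we need, and one incompletely filled cube does not affect the limit. Hence
\[
e_+(\rho)+\Eb\rho\le\rho^2\Big(\frac1{2g}\int|\nabla\psi|^2+2\pi a\int|\psi|^4+o(1)\Big).
\]
We let $\rho\to0$, then $g\to\infty$, and finally choose $\psi$ with $\int|\psi|^4$ close to one.

\subsection{Lower bound}

Let $\mu=4\pi a\rho=4\pi agh^2$. We first claim that on states supported in a cube of side $h^{-1}$, uniformly in $n$ and $m$,
\begin{equation}\label{eq:cell}
K_{n,m}-\tfrac12\mu(n+m)\ge-2\pi ag^2h\,\big(1+o(1)\big).
\end{equation}
If $(n+m)h$ exceeds a constant depending on $g$, the left side is nonnegative by \eqref{eq:box}. Otherwise $\mu(n+m)=O(h)$. If $n\ne m$, then $\cN_R\ge1$, so $K\ge c$ and the left side is again nonnegative. If $n=m$, we may pass to a subsequence with $nh\to g'\in[0,\infty)$. For $g'=0$ we use $K\ge0$. For $g'>0$ we apply Theorem~\ref{thm:GP} with $W$ equal to a large multiple of the distance from the unit cube. As the multiple grows, the GP minimizer concentrates on the cube, and by the Schwarz inequality the lower limit of $E^{\GP}$ is at least $2\pi ag'$. Thus $K\ge2\pi ag'^2h-o(h)$. Since $g'^2-2gg'\ge-g^2$, this proves \eqref{eq:cell}.

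The usual IMS localization of the individual particles would break pairs near the boundaries of the cubes, which is too costly. We therefore localize isolated pairs as a whole. Fix a small $\delta>0$ and a grid of cells of side $(1-\delta)/h$, labelled by $\nu\in\mathbb Z^3$. Choose smooth functions $\chi_\nu\ge0$, supported within distance $\delta/4h$ of cell $\nu$, with $\sum\chi_\nu^2=1$ and $\sum|\nabla\chi_\nu|^2\lesssim h^2/\delta^2$. Let $\mathcal C$ be the set of points within distance $\delta/h$ of a cell boundary. With $\lambda=(\ln h)^2$ we put
\[
s_p=\chi(|r_p|/\lambda)\,\chi(8|r_p|/d_p)\,\big(1-\chi(d_p/R)\big).
\]
This function vanishes unless $p$ is isolated, and its gradient with respect to all variables is bounded. The gradient is nonzero only if $p$ is isolated and $|r_p|\ge\lambda$, $|r_p|\ge d_p/8$ or $d_p\le2R$. For normalized $\Psi\in\cH_{N,N}$, Lemma~\ref{lem:apriori} and \eqref{eq:tail} give
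\begin{equation}\label{eq:sp}
\sum_p\la|\nabla s_p|^2\ra\lesssim K(\Psi)+Ne^{-c\lambda}.
\end{equation}

Let $(\mathbf e_\nu)$ be the standard basis of $\ell^2(\mathbb Z^3)$. To a particle at $z$ that is not in an isolated pair we attach the unit vector $\mathbf e(z)=\sum_\nu\chi_\nu(z)\mathbf e_\nu$. To an isolated pair $p=(i,j)$ we attach the normalization of
\begin{equation}\label{eq:label}
s_p\sum_\nu\chi_\nu(X_p)\,\mathbf e_\nu\otimes\mathbf e_\nu+(1-s_p)\,\mathbf e(x_i)\otimes\mathbf e(y_j).
\end{equation}
The vector \eqref{eq:label} has norm at least $2^{-1/2}$, as all entries are nonnegative. It does not depend on $s_p$ if $X_p\notin\mathcal C$ and $|r_p|\le2\lambda$. The tensor product of the attached vectors is a real unit vector $\mathbf E\in\ell^2(\mathbb Z^3)^{\otimes2N}$. It is a Lipschitz function of the configuration, and it is covariant under permutations of particles of equal spin. Each factor is orthogonal to its derivatives, so
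\[
\|\nabla\mathbf E\|^2\lesssim\frac{Nh^2}{\delta^2}+\sum_p|\nabla s_p|^2\,\one(X_p\in\mathcal C).
\]

The components $\Psi_{\boldsymbol\nu}$ of $\Psi\mathbf E$ are indexed by the assignments $\boldsymbol\nu$ of a cell to each particle. They satisfy
\[
\sum_{\boldsymbol\nu}|\Psi_{\boldsymbol\nu}|^2=|\Psi|^2,\qquad\sum_{\boldsymbol\nu}K(\Psi_{\boldsymbol\nu})=K(\Psi)+\big\la\|\nabla\mathbf E\|^2\big\ra .
\]
In $\Psi_{\boldsymbol\nu}$, the particles assigned to one cell lie in a cube of side $h^{-1}$, and those of equal spin are antisymmetric. Two interacting particles can be assigned to different cells only if they lie in $\mathcal C$ and do not form a pair with $s_p=1$. By \eqref{eq:count}, the number of interacting pairs of particles that do not form a pair with $s_p=1$ is $\lesssim\cP_s$ for a fixed $s$, and $\la\cP_s\ra\lesssim K(\Psi)$.

We now drop the interactions between different cells, apply \eqref{eq:cell} in each cell, and average over the translations of the grid. A given point lies in $\mathcal C$ with probability $O(\delta)$. For $\Psi$ supported in the box of side $L$, we obtain with \eqref{eq:sp}
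\[
(1+C\delta)K(\Psi)\ge\mu N-\Big(\frac{Lh}{1-\delta}+3\Big)^3\,2\pi ag^2h\,\big(1+o(1)\big)-C\,\frac{Nh^2}{\delta^2}.
\]
We divide by $L^3$ and take the thermodynamic limit. Since $gh^2=\rho$, the result is
\[
(1+C\delta)\big(e_-(\rho)+\Eb\rho\big)\ge\rho^2\Big(4\pi a-\frac{2\pi a\,(1+o(1))}{(1-\delta)^3}-\frac C{g\delta^2}\Big).
\]
Letting $\rho\to0$, then $g\to\infty$ and then $\delta\to0$ proves Theorem~\ref{thm:TL}.

\appendix
\section{Properties of the two-body and four-body problems}

The first lemma was used in the proof of Lemma~\ref{lem:apriori}. The second one relies on Lemma~\ref{lem:apriori} and was used in Step~2.

\begin{lemma}\label{lem:neumann}
Let $B_s\subset\R^3$ be the ball of radius $s\le\infty$ around the origin, and let $Q$ project onto the complement of $\varphi$ in $L^2(B_s)$. For all large $s$ and $f\in H^1(B_s)$,
\[
\mathfrak q(f):=\int_{B_s}2|\nabla f|^2+(V+\Eb)|f|^2\ge c\|Qf\|^2-Ce^{-cs}\|f\|^2 .
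\]
\end{lemma}

\begin{proof}
For $s=\infty$ this is the spectral gap $c_1\in(0,\Eb]$ of $-2\Delta+V$. For finite $s$ choose $\chi_1^2+\chi_2^2=1$ with $\chi_1=1$ on $B_{s/2}$, $\chi_1=0$ near $\partial B_s$ and $|\nabla\chi_k|\lesssim s^{-1}$. If $f=Qf$, then $|\la\varphi,\chi_1f\ra|\lesssim e^{-cs}\|f\|$, and the IMS formula gives $\mathfrak q(f)\ge(c_1-Cs^{-2})\|f\|^2$. Since $V$ is bounded, it follows that $\mathfrak q(f)\ge c\|f\|_{H^1}^2$. For any $f$, integration by parts and the trace theorem give $|\mathfrak q(\varphi,f)|=2|\int_{\partial B_s}f\,\partial_n\varphi|\lesssim e^{-cs}\|f\|_{H^1}$. Writing $f=z\varphi+Qf$, we obtain $\mathfrak q(f)\ge c\|Qf\|^2_{H^1}-Ce^{-cs}|z|(|z|+\|Qf\|_{H^1})$, which implies the claim.
\end{proof}

\begin{lemma}\label{lem:scatt}
The number $a$ in \eqref{eq:a} is finite. With $\omega_0=a(1-\chi(|Y|))/|Y|$, there is a real antisymmetric function $w_0$ such that $\sk([1-\omega_0]-w_0)=0$ and $e^{c\sqrt{1+|\xi|^2}}w_0\in H^2(\R^9)$ for some $c>0$.
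\end{lemma}

\begin{proof}
Write $\sk(\vartheta)$ for the quadratic form of $\sk$, and let $(\Pi\vartheta)(Y)=\int\varphi_2\vartheta\,dr_1dr_2$. We apply Lemma~\ref{lem:apriori} to the product of an antisymmetric $\vartheta\in H^1(\R^9)$ and a function of the centre of mass whose kinetic energy tends to zero. This shows that $\cQ$, $\la\cS\ra$ and $s^{-3}\la\cN_s\ra$, evaluated in $\vartheta$, are $\lesssim\sk(\vartheta)$. If $|\xi|\le s$, then $\cN_{2s}=4$. Hence
\begin{equation}\label{eq:A1}
\int_{|\xi|\le s}|\vartheta|^2\lesssim s^3\,\sk(\vartheta)\qquad\text{for }s\ge R .
\end{equation}

We also claim that
\begin{equation}\label{eq:A2}
\|\vartheta\|^2\lesssim\sk(\vartheta)+\|\Pi\vartheta\|^2 .
\end{equation}
Let $A=\{|Y|>2R,\ |r_1|,|r_2|<|Y|/5\}$. On $A$ the pairs $(1,1)$ and $(2,2)$ are isolated. Conversely, suppose that both are isolated with $d_p>3R$. Then $|Y|\ge7d_p/8$ for both, so the configuration lies in $A$ or has $\cS\ge1$. Thus the squared norm of $\vartheta$ outside $A\cup\tau A$ is at most $\la\cN_{3R}+\cS\ra\lesssim\sk(\vartheta)$. On $A$ we project onto $\varphi$ in $r_1$ and $r_2$, as in the proof of Lemma~\ref{lem:J}, and find $\|\one_A\vartheta\|^2\lesssim\cQ(\vartheta)+\|\Pi\one_A\vartheta\|^2$. Outside $A$ we have $\varphi_2\lesssim e^{-c|\xi|}$, so $\|\Pi\one_{A^c}\vartheta\|^2\lesssim\sk(\vartheta)$ by \eqref{eq:A1}. This proves \eqref{eq:A2}.

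By \eqref{eq:A1}, $|\la F,\vartheta\ra|^2\lesssim\sk(\vartheta)$, so $a$ is finite. By the parallelogram law, a minimizing sequence $w_k$ in \eqref{eq:a} is a Cauchy sequence for $\sk(\cdot)^{1/2}$. By \eqref{eq:A1} it converges locally in $L^2$ to a function $w$, and
\[
\sk w=F,\qquad8\pi a=\la[1]-w,F\ra .
\]
The limit does not depend on the minimizing sequence, so $w$ is invariant under simultaneous rotations of $Y,r_1,r_2$. Since each $w_k$ has compact support, \eqref{eq:A1} applied to the differences $w_k-w_{k'}$ also gives
\begin{equation}\label{eq:A3}
\int_{|\xi|\le s}|w|^2=o(s^3)\qquad\text{as }s\to\infty .
\end{equation}
By elliptic regularity the local $H^2$ norms of $w$ grow at most polynomially.

Applying $\Pi$ to the equation, we find $-\Delta\Pi w=\Pi(F-\mathcal Vw)$. The right side is radial. It decays exponentially in $L^2$, because $|\mathcal V\varphi_2|\lesssim e^{-c|\xi|}$. By antisymmetry its integral is
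\[
\la\varphi_2,F\ra-\la\mathcal V\varphi_2,w\ra=\tfrac12\la[1]-w,F\ra=4\pi a .
\]
The function $\Pi w$ differs from the Newtonian potential of the right side by a harmonic function, which vanishes by \eqref{eq:A3} and the mean value property. By Newton's theorem, $\Pi w-\omega_0$ decays exponentially in $L^2$.

Let $w_0=w-[\omega_0]$. Then $\sk([1-\omega_0]-w_0)=0$. Both
\[
\sk w_0=F+[\Delta\omega_0]-(1-\tau)(\mathcal V\omega_0\varphi_2)\qquad\text{and}\qquad\Pi w_0=\Pi w-\omega_0+\Pi\tau(\omega_0\varphi_2)
\]
decay exponentially in $L^2$. For the last term this follows from $\varphi_2\cdot\tau\varphi_2\lesssim e^{-c|\xi|}$.

We finish with Agmon's method \cite{Agmon}. Let $b=\exp(\delta\min\{|\xi|,2s-|\xi|\})$ with $\delta>0$ small. Then $bw_0\in H^1$ is antisymmetric, and
\[
\sk(bw_0)\le\la b\,\sk w_0,bw_0\ra+\delta^2\|bw_0\|^2\le C\|bw_0\|+\delta^2\|bw_0\|^2 .
\]
Moreover, $|b(\xi)-b(Y,0,0)|\le b(\xi)(e^{\delta(|r_1|+|r_2|)}-1)$, and so
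\[
\|\Pi(bw_0)\|\le\|b(\cdot,0,0)\,\Pi w_0\|+C\delta\|bw_0\|\le C+C\delta\|bw_0\| .
\]
The constants do not depend on $s$ or on small $\delta$. Inserting both bounds in \eqref{eq:A2}, we see that for small $\delta$ the norm $\|bw_0\|$ is bounded uniformly in $s$. Thus $e^{\delta|\xi|}w_0\in L^2$, and elliptic regularity gives the decay in $H^2$.
\end{proof}

\end{document}
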